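\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem{conjecture}[prop]{Conjecture}

\def\p{\partial}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\Ric{{\rm Ric}}
\def\Vol{{\rm Vol}}
\def\eps{\varepsilon}
\def\cC{\mathcal{C}}
\def\cR{\mathcal{R}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cI{\mathcal{I}}
\def\cE{\mathcal{E}}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{Type I Ricci Curvature Bound for K\"ahler-Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Ricci curvature satisfies a pointwise Type I bound at every finite time singularity of the K\"ahler-Ricci flow over a closed K\"ahler manifold. In particular, the Ricci curvature is uniformly bounded along the normalized flow on every Fano manifold. As a consequence, the volume form vanishes at a polynomial rate at each point of the null locus, which confirms a conjecture of Z. Zhang for the K\"ahler-Ricci flow. The main tool is a Schauder type estimate for the complex Hessian on polarized K\"ahler manifolds, with a constant depending only on bounds for the Ricci curvature and the volume.
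\end{abstract}

\section{Introduction}

Throughout, $X$ is a closed K\"ahler manifold of complex dimension $n\ge 2$. Suppose that the K\"ahler-Ricci flow
\begin{equation}\label{eq:krf}
\frac{\p\omega(t)}{\p t}=-\Ric(\omega(t)),\qquad \omega(0)=\omega_0,
\end{equation}
has maximal existence time $T<\infty$. Its limiting class is $[\omega_T]=[\omega_0]-2\pi Tc_1(X)$.

In \cite{Z}, Z. Zhang proved that the flow has a weak limit at time $T$. He also studied how assumptions on the Ricci and scalar curvatures control that limit, and he made two conjectures. The first is that the metric potential stays bounded. The second is that the volume form tends to zero exactly at the points of ${\rm Null}([\omega_T])$, the union of the positive dimensional subvarieties of zero limiting volume. Behind both lies the question of which curvature bounds the flow actually satisfies.

Much has been learned since. By Hacon-Xie \cite[Theorem 1.4]{HX}, there is a surjective holomorphic map $\Phi:X\to Y$ with connected fibres onto a normal compact K\"ahler space $(Y,\omega_Y)$, with $[\omega_T]=[\Phi^*\omega_Y]$. This implies the first conjecture. Jian-Song \cite[Theorem 1.1, Proposition 2.1]{JS1} proved that
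\begin{equation}\label{eq:JS1}
\Phi^*\omega_Y\le C\omega(t),\qquad -C\le R\le\frac{C}{T-t},
\end{equation}
where $R$ is the scalar curvature. In \cite[Theorem 1.1]{JS2} they proved that, for the distance of $(X,\omega(t))$,
\begin{equation}\label{eq:JS2}
{\rm diam}\,\Phi^{-1}(y)\le C\sqrt{T-t}\quad\text{for all }y\in Y.
\end{equation}
When $Y$ is a point, these are Perelman's estimates on Fano manifolds \cite{ST}.

The full curvature tensor obeys a Type I bound for $n=2$ \cite{CHM,CCHZ,XZ}, but not in general, even on Fano manifolds \cite{LTZ}. The intermediate case of the Ricci curvature has remained open. On Fano manifolds a Ricci bound appears as a hypothesis in \cite{ST}, and Tian and Z. L. Zhang \cite{TZ} proved a bound in $L^4$. The proofs of the Hamilton-Tian conjecture by Bamler \cite{Ba} and Chen-Wang \cite{CW} proceed without a Ricci bound. We prove the pointwise bound in full generality.

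\begin{theorem}\label{th:main}
If the flow (\ref{eq:krf}) over a closed K\"ahler manifold becomes singular at $T<\infty$, then there is a constant $C$ such that
$$|\Ric(\omega(t))|\le\frac{C}{T-t}\quad\text{on }X\times[0,T).$$
\end{theorem}

The following special case uses Perelman's estimates in place of \cite{HX,JS1}.

\begin{theorem}\label{th:fano}
Let $X$ be a Fano manifold and $\omega_0\in2\pi c_1(X)$. Along the normalized flow $\p_t\omega=-\Ric(\omega)+\omega$, the Ricci curvature is uniformly bounded on $X\times[0,\infty)$.
\end{theorem}

The rate in Theorem \ref{th:main} is attained at every point of the null locus.

\begin{theorem}\label{th:null}
In the setting of Theorem \ref{th:main}, there are $c,C>0$ such that at every point of ${\rm Null}([\omega_T])$, for all $t$ close to $T$,
$$\frac{c}{T-t}\le R\le\frac{C}{T-t},\qquad c(T-t)^C\le\frac{\omega(t)^n}{\omega_0^n}\le C(T-t)^c.$$
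\end{theorem}

Outside the null locus the flow converges smoothly to a K\"ahler metric, by Collins-Tosatti \cite{CT}. So Theorem \ref{th:null} proves the second conjecture, \cite[Conjecture 5.2]{Z}, for the K\"ahler-Ricci flow itself. (The normalization used in \cite{Z} makes no difference in finite time.)

\vspace{0.1in}

These results come from a linear elliptic estimate on a single time slice.

\begin{definition}
A closed pointed K\"ahler manifold $(X,\omega,x)$ is $\kappa$-admissible if $|\Ric|\le1$, $\Vol\,B(x,1)\ge\kappa$, and $B(x,1)$ lies in an open set $U$ with the following properties. The set $U$ admits a complete K\"ahler metric, and it carries a hermitian holomorphic line bundle with curvature form $\lambda^{-1}\omega$ for some real $\lambda\ge1$.
\end{definition}

\begin{theorem}\label{th:schauder}
Let $(X,\omega,x)$ be $\kappa$-admissible and $0<\alpha<1$. Every smooth real function $u$ on $B(x,1)$ satisfies
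$$|\ddb u|(x)\le C(n,\kappa,\alpha)\Big(\sup_{B(x,1)}|u|+\|\Delta u\|_{C^\alpha(B(x,1))}\Big).$$
\end{theorem}

No bound on the sectional curvature or the injectivity radius is assumed. The model for this estimate is the description of harmonic functions of at most quadratic growth on Calabi-Yau cones, due to Hein-Sun \cite{HS}; see Chiu-Sz\'ekelyhidi \cite{CS} for singular cones. The proof also uses Colding's monotonicity formula \cite{Co}, the function theory of Donaldson-Sun \cite{DS1,DS2}, and the volume minimization principle of Martelli-Sparks-Yau \cite{MSY}. One step is a weak \L ojasiewicz inequality, in the spirit of Colding-Minicozzi \cite{CM}, which allows cones with singular cross-section.

\vspace{0.1in}

Section 2 explains the plan and constructs the objects used later. Theorem \ref{th:schauder} is proved in Section 3, and the three theorems on the flow in Section 4. Section 5 contains some remarks.

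\vspace{0.1in}

\noindent{\bf Notations:} $c$ and $C$ are positive constants which may change from line to line. Subscripts $p,q$ denote covariant derivatives in a unitary frame, and $\Delta u=u_{p\bar p}$. Distances are normalized so that $|z|$ is the distance to the origin for $\ddb|z|^2$ on $\mathbb{C}^n$. Integrals are taken against $\omega^n/n!$ unless a form is written. A {\it potential} is a function $\phi$ with $\ddb\phi=\omega$. For any real function $\phi$ we put
$$e(\phi)=|\p\phi|^2-\phi.$$
We write $B(r)=B(x,r)$ and $B_j=B(2^{-j})$. Working {\it at scale $j$} means that the metric, and the real functions called $\rho$, $\phi$ or $u$, are multiplied by $4^j$.

\section{The Plan and Basic Constructions}

To prove Theorem \ref{th:schauder}, we show that on each $B_j$ the function $u$ is within $C4^{-j}$ of a pluriharmonic function. At all but a bounded number of scales, $X$ is close to a cone. On a cone, a harmonic function decays at least quadratically modulo pluriharmonic functions. This is exactly the rate we need, so the errors at the different scales have to be summable. But the natural errors $\delta_j$ are only square summable. The gap is closed in three steps.

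\begin{itemize}
\item The loss at scale $j$ is governed by a smaller quantity $z_j$, the distance from an approximate squared radius to the set of potentials (Subsection 3.1).
\item This quantity satisfies $z_{j+1}\le z_j-cz_j^5/\delta_j^4+C\delta_j^2$ (Subsection 3.2).
\item The tails of $\sum\delta_j^2$ decay at a definite rate, by the algebraic structure of the cones (Subsections 3.3 and 3.4).
\end{itemize}
Together these give $\sum z_j\le C$.

We freely use the standard estimates for non-collapsed manifolds with bounded Ricci curvature. These are volume comparison, the mean value, Harnack and gradient estimates, Green's function bounds, and the cutoff functions with bounded Laplacian of \cite{CC}. With Bochner's formula they bound $|h|$, $|\nabla h|$ and $\|\nabla^2h\|_{L^2}$ for a harmonic function $h$ by its $L^1$ norm on a larger ball.

We use H\"ormander's estimate in the following form \cite{De}. Suppose that a manifold admits a complete K\"ahler metric, and that the curvature of a line bundle plus $\Ric(\omega)$ is at least $\vartheta>0$. Then for each smooth section $\xi$ there is a holomorphic section $F$ with $\int|\xi-F|^2\le\int|\bar\p\xi|_\vartheta^2$.

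\subsection{Limit cones}

Consider $\kappa$-admissible manifolds $(X_i,x_i)$ at scales $j_i\to\infty$. Suppose that they converge to a metric cone $\cC$, with $x_i$ tending to the vertex. Let $r$ be the radius of $\cC$.

By \cite{An,CC,CCT}, the singular set of $\cC$ is closed and has real codimension at least four. The regular set is Ricci-flat K\"ahler with potential $r^2$, the convergence is $C^{1,\alpha}$ there, and volumes converge. A holomorphic function on an open subset of $\cC$ is a locally bounded function that is holomorphic on the regular part. Let $\cR_D$ be the space of those on $\cC$ which are homogeneous of degree $D$.

We need the following facts from \cite[Section 2]{DS2} and \cite[Theorem 1]{LS}. They apply because $\cC$ is its own tangent cone at the vertex.
\begin{itemize}
\item The degrees form a discrete set with finite multiplicities, called the {\it spectrum}, and $\cR_0=\mathbb{C}$. A holomorphic function on a ball about the vertex is a locally uniformly convergent sum of homogeneous ones. Different degrees are orthogonal on each such ball.
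\item The ring $\cR=\bigoplus\cR_D$ is finitely generated. Homogeneous generators identify $\cC$ with an irreducible affine variety of dimension $n$.
\end{itemize}

The next lemma is also the work of Donaldson-Sun. We recall the argument to show that a local polarization suffices.

\begin{lemma}\label{le:DS}
(a) For each $\eps>0$ there is $m\in\mathbb{N}$ such that, along a subsequence, $B(x_i,m^{-1/2})$ carries a potential $\phi$ with $|\phi-{\rm dist}(x_i,\cdot)^2|\le\eps/m$, and a holomorphic section $\sigma$ of $K_{X_i}^m$ with $\frac12\le|\sigma|\le2$.

(b) Suppose that every fixed ball about $x_i$ carries, for large $i$, potentials converging to $r^2$. Then each element of $\cR$ is a locally uniform limit of holomorphic functions on balls in $X_i$ with radii tending to infinity.
\end{lemma}

\begin{proof}
(a) Since $j_i\to\infty$, the given line bundle has a power $L$ with curvature $(1+o(1))\omega$, and $L\otimes K_{X_i}$ has curvature $\omega+o(1)$. Apply the construction of \cite[Section 3]{DS1} to both bundles, as follows.

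Take a cutoff $\xi$, compactly supported in the regular part of $\cC$, with $\int(|\nabla\xi|^2+(1-\xi)^2)e^{-r^2}$ small. Its support lies in the cone over a compact smooth domain in the regular part of the link. Over that cone the two connections subconverge to the model connection twisted by flat unitary connections. By Dirichlet's approximation theorem, a single power $m$ makes both holonomies as close to trivial as we wish.

In the metric $m\omega$, the product of $\xi$ and the Gaussian section then transplants to almost holomorphic sections of the two $m$-th powers. H\"ormander's estimate on $U$ and the gradient estimate give holomorphic sections $s,s'$ whose squared norms are uniformly close to $e^{-m\,{\rm dist}^2}$ on $B(x_i,m^{-1/2})$. Take $\sigma=s'/s$, and let $\phi$ be the appropriate multiple of $-\log|s|^2$.

(b) Cut the function off near the singular set and transplant it. Then apply H\"ormander's estimate with weight $e^{-\phi}$ on a sublevel set of the potential $\phi$, which is Stein.
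\end{proof}

\subsection{Radial functions}

Let $(X,\omega,x)$ be $\kappa$-admissible. After multiplying $\omega$ by a constant depending on $n$ and $\kappa$, we may assume that $B(100)\ne X$. Let $G_y$ be the Dirichlet Green's function with pole $y$ of a domain between $B(9)$ and $B(10)$. On $B(2)$ it is comparable to ${\rm dist}(y,\cdot)^{2-2n}$, and $|\nabla G_y|\le C\,{\rm dist}(y,\cdot)^{1-2n}$.

Define $\rho$ and $v$ by
$$\rho^{1-n}=G_x,\qquad v=|\p\rho|^2/\rho.$$
Then $v\le C$ on $B(2)$, and $\Delta\rho=nv$. Bochner's formula gives Colding's identity \cite{Co}: away from $x$,
$$\Delta(vG_x)=\Theta:=\rho^{-n}\big(|\rho_{p\bar q}-vg_{p\bar q}|^2+|\rho_{pq}|^2+\Ric(\p\rho,\bar\p\rho)\big)\ge-C\rho^{1-n}.$$
Integrating against cutoff functions of annuli gives $\int_{B_0}|\Theta|\le C$.

The function $vG_x+\int_{B_0}G_y\Theta(y)\,dy$ is harmonic on $B_0\setminus\{x\}$, and its $L^1$ norm on $B(r)$ is at most $Cr^2$. Hence it equals $c_0G_x+H$, where $|c_0|\le C$ and $H$ is harmonic with $|H|\le C$ on $B_1$. Put
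$$v_j=c_0-\int_{B_j}\Theta,\qquad \mu_j=2^{-j}+\int_{B_j\setminus B_{j+1}}|\Theta|,\qquad \hat\mu_j=\sum_{k\ge0}\frac{\mu_k}{(1+\eta|j-k|)^2}.$$
The number $\eta\in(0,\frac1{10}]$ will be fixed at the end of Subsection 3.2. We have $\sum\mu_j\le C$, and for $j<k$,
\begin{equation}\label{eq:drop}
|v_k-v_j|\le\sum_{j\le l<k}\mu_l\le v_k-v_j+C2^{-j}.
\end{equation}

By construction,
$$(v-v_j)G_x=H-\int_{B_j}(G_y-G_x)\Theta(y)\,dy-\int_{B_0\setminus B_j}G_y\Theta(y)\,dy.$$
Let $j\ge6$ and $y\in B_k\setminus B_{k+1}$. If $k\ge j$, the average of $|G_y-G_x|/G_x$ over $B_{j-5}$ is at most $C2^{j-k}$. If $k<j$, the average of $G_y/G_x$ is at most $C2^{k-j}$. So at scale $j$,
\begin{equation}\label{eq:vosc}
\int_{B(32)}|v-v_j|\le C\hat\mu_j.
\end{equation}

The flux of $G_x$ through its level sets is constant. By the coarea formula,
\begin{equation}\label{eq:flux}
\int\chi(\rho)\,v=c_n\int_0^\infty\chi(t)t^{n-1}dt
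\end{equation}
for compactly supported $\chi$, with a dimensional constant $c_n>0$. With (\ref{eq:vosc}), this shows that $v_j\ge c$ when $\hat\mu_j$ is small.

We call $j$ {\it $\eps$-conical} if $\hat\mu_j\le\eps^2$ and, at scale $j$, the pointed ball $B(1/\eps)$ is $\eps$-Gromov-Hausdorff close to a ball about the vertex of a metric cone. The following lemma is a variant of the sharp Poisson regularization in \cite{CJN}. What matters here is that consecutive functions differ only by $O(\hat\mu_j)$.

\begin{lemma}\label{le:rho}
Let $\eps$ be small and let $j$ be $\eps$-conical. At scale $j$ there is a function $\rho_j$ on $B(32)$ with $\Delta\rho_j=n$, $|\nabla\rho_j|\le C$, and
\begin{gather}
\int_{B(16)}\big(|e(\rho_j)|+|(\rho_j)_{pq}|^2\big)\le C\hat\mu_j,\label{eq:rho1}\\
\int\chi(\rho_j)=c_nv_j^{n-1}\int_0^\infty\chi(t)t^{n-1}dt+O(\hat\mu_j)\label{eq:rho2}
\end{gather}
for each smooth $\chi$ vanishing on $[1,\infty)$. If $j+1$ is also $\eps$-conical, then $|\rho_j-\rho_{j+1}|\le C\hat\mu_j$ on $B(15)$. Finally, $\rho_j-{\rm dist}(x,\cdot)^2\to0$ uniformly as $\eps\to0$.
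\end{lemma}

\begin{proof}
Put
$$\rho_j=\frac{\rho}{v_j}+n\int_{B(32)}G_y\Big(\frac{v(y)}{v_j}-1\Big)dy.$$
Then $\Delta\rho_j=n$. The integral term has bounded gradient, and by (\ref{eq:vosc}) its $W^{1,1}$ norm is at most $C\hat\mu_j$. Since $e(\rho/v_j)=(v/v_j-1)\rho/v_j$, we get the bound on $e(\rho_j)$. The Hessian bound follows by integrating
\begin{equation}\label{eq:bochner}
\Delta e(\rho_j)=|(\rho_j)_{p\bar q}-g_{p\bar q}|^2+|(\rho_j)_{pq}|^2+\Ric(\p\rho_j,\bar\p\rho_j)
\end{equation}
against a cutoff, because $|\Ric|\le4^{-j}\le\hat\mu_j$. Formula (\ref{eq:rho2}) follows from (\ref{eq:vosc}) and (\ref{eq:flux}). The difference $\rho_j-\rho_{j+1}$ is harmonic on $B(16)$, with $L^1$ norm at most $C\hat\mu_j$.

As $\eps\to0$, $G_x$ subconverges to a harmonic function on a punctured cone which is comparable to $r^{2-2n}$. By separation of variables it is a multiple of $r^{2-2n}$. Thus $\rho_j$ tends to a multiple of $r^2$, and $\Delta\rho_j=n$ fixes the multiple.
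\end{proof}

\subsection{Necks}

For an $\eps$-conical $j$, define at scale $j$
$$N_j(u)^2=\inf_h\int(u-h)^2(1-\rho_j)_+^2,\qquad z_j^2=\inf_\phi\int(\rho_j-\phi)^2(1-\rho_j)_+^2.$$
Here $h$ runs over the pluriharmonic functions and $\phi$ over the potentials on $\{\rho_j<1\}$. If there is no potential, then $z_j=\infty$.

\begin{definition}
An $\eps$-neck is an interval $[a,b]$ of $\eps$-conical integers, with $b\ge a+3$, such that $\sum_{j=a}^b\hat\mu_j\le\eps^2$ and $z_j\le\eps/2$ for $a\le j\le a+3$. For $j\in[a,b]$ we put
$$\delta_j^2=\hat\mu_j+\frac{\eps^2}{(1+\eta(j-a))^2},\qquad S(j)=1+\min(j-a,\,b-j).$$
\end{definition}

Note that $\delta_j\le2\eps$ and $\delta_k\le(1+\eta|j-k|)\delta_j$.

\begin{lemma}\label{le:cover}
For small $\eps$, every finite interval of non-negative integers is the disjoint union of at most $C$ $\eps$-necks and at most $C$ single integers, where $C=C(n,\kappa,\eta,\eps)$.
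\end{lemma}

\begin{proof}
By Lemmas \ref{le:DS}(a) and \ref{le:rho} and an argument by contradiction, there are $\eps'\le\eps$ and $M$ with the following property. Among any $M$ consecutive $\eps'$-conical integers, there are four consecutive ones with $z_j\le\eps/2$.

We have $\sum\hat\mu_j\le C$, and almost volume cones are almost metric cones \cite{CC}. So by volume monotonicity, only a bounded number of integers fail to be $\eps'$-conical. Divide the others into a bounded number of intervals with $\sum\hat\mu_j\le\eps^2$, and discard at most $M$ initial elements of each.
\end{proof}

\section{The Complex Hessian Estimate}

In Subsections 3.1 and 3.2, $[a,b]$ is an $\eps$-neck with $\eps$ small, and all constants depend only on $n$ and $\kappa$.

\subsection{Harmonic functions modulo pluriharmonic functions}

Let $a+3\le j\le b$, and assume that $z_{j-3}\le2\delta_j$. We work at scale $j$, and write
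$$\delta=\delta_j,\qquad\beta=\beta_j=z_{j-3}+\delta_j^2\le3\delta.$$
There is a potential $\phi=\phi_j$ on $B(5)$ with
\begin{equation}\label{eq:phi}
|\phi-\rho_j|+|\nabla(\phi-\rho_j)|\le C\beta,\qquad\|e(\phi)\|_{L^2}+\|\phi_{pq}\|_{L^2}\le C\delta,\qquad e(\phi)\le0.
\end{equation}
Indeed, take the potential that realizes $z_{j-3}$. Then $\phi-\rho_j$ is harmonic, with $L^2$ norm at most $C\beta$ on $B(7)$. Together with (\ref{eq:rho1}), this gives the first two estimates and $\|e(\phi)\|_{L^1(B(6))}\le C\beta$. As in (\ref{eq:bochner}) we have $\Delta e(\phi)\ge-C\delta^2$, so $e(\phi)\le C\beta$ on $B(5)$ by the mean value inequality. Adding $C\beta$ to $\phi$ gives the last estimate. In particular $\phi\ge0$.

For $t\le1$, let $w=w_t=(t-\phi)_+$. For a smooth complex function $\xi\in L^2(w^2)$ on the Stein manifold $\{\phi<t\}$, put
$$\cD_t(\xi)=\int|\bar\p\xi|^2w^3-3(1-\beta)\inf_{F\text{ holomorphic}}\int|\xi-F|^2w^2.$$
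Given a real harmonic function $u$ on $B(2)$, let $h$ be the pluriharmonic function on $\{\phi<t\}$ closest to $u$ in $L^2(w^2)$. We write
$$u_t=u-h,\qquad\cI(t)=\int u_t^2w^2.$$
Thus $u_t$ is orthogonal to all holomorphic functions in $L^2(w^2)$.

\begin{lemma}\label{le:mono}
We have $\cD_t\ge0$. If $j<b$, then
$$N_{j+1}(u)^2\le(1+C\beta_j)N_j(u)^2-c\inf_{1/2\le t\le3/4}\cD_t(u_t).$$
\end{lemma}

\begin{proof}
For the first claim we use the twisting argument of Berndtsson-Charpentier \cite{BC}. Since $w\le1$ and $|\Ric|\le\beta$,
$$\Ric-\ddb\log w^4\ge\vartheta_1+\vartheta_2,\qquad\vartheta_1=\frac{4(1-\beta)\omega}{w},\quad\vartheta_2=\frac{4\sqrt{-1}\p\phi\wedge\bar\p\phi}{w^2}.$$
Work on $\{\phi<t'\}$ with $t'<t$. Choose a holomorphic $F$ so that $(\xi-F)/w$ is orthogonal to the holomorphic functions in $L^2(w^4)$. Its $\bar\p$ is $\bar\p\xi/w+(\xi-F)\bar\p\phi/w^2$. By Cauchy-Schwarz, the squared norm of this sum for $\vartheta_1+\vartheta_2$ is at most that of the first term for $\vartheta_1$ plus that of the second for $\vartheta_2$. So H\"ormander's estimate gives
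$$\int|\xi-F|^2w^2\le\frac{1}{4(1-\beta)}\int|\bar\p\xi|^2w^3+\frac14\int|\xi-F|^2w^2.$$
Absorb the last term and let $t'\to t$. This proves $\cD_t\ge0$.

The function $\cI$ is non-decreasing, and $\cI(t')\le\int u_t^2w_{t'}^2$ for $t'<t$. Hence $\cI'(t)\ge2\int u_t^2w$ wherever $\cI$ is differentiable. Since $e(\phi)\le0$,
$$\Delta w^3=6w|\p\phi|^2-3nw^2\le6tw-3(n+2)w^2.$$
Integrate the same inequality for $w_{t'}$ against $u_t^2$, and let $t'\to t$. We get
$$2(1-\beta)\cI+\tfrac23\cD_t(u_t)=\tfrac23\int|\p u_t|^2w^3\le t\cI'-(n+2)\cI.$$
Since $\cI$ is monotone, $(t^{-n-4+2\beta}\cI)'\ge\frac23\cD_t(u_t)$ holds in the sense of distributions. Comparing the weights by (\ref{eq:phi}) and Lemma \ref{le:rho}, we also have
\begin{equation}\label{eq:compare}
N_{j+1}(u)^2\le4^{n+4}\,\cI(\tfrac14+C\beta),\qquad\cI(1-C\beta)\le N_j(u)^2.
\end{equation}
Integration in $t$ finishes the proof.
\end{proof}

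\subsection{The distance to the potentials}

We now apply Lemma \ref{le:mono} to the harmonic function $\rho_j-\phi_j$ itself.

\begin{lemma}\label{le:z}
There is $c_1\in(0,\frac15]$ such that, if $a+3\le j<b$, $z_{j-3}\le2\delta_j$ and $z_j\le\delta_j$, then
\begin{equation}\label{eq:z}
z_{j+1}\le z_j-c_1\frac{z_j^5}{\delta_j^4}+C\delta_j^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $z=z_j$ and, in this proof, $\rho=\rho_j$. We have $N_j(\rho-\phi)=z$ and $z_{j+1}\le N_{j+1}(\rho-\phi)+C\delta^2$. We may assume that $N_{j+1}(\rho-\phi)\ge z/2$, and that $z\ge K\delta^2$ for a large constant $K$, since otherwise (\ref{eq:z}) is clear.

Fix $t\in[\frac12,\frac34]$, and put $u=(\rho-\phi)_t$ and $s=\delta+\cD_t(u)^{1/2}/z$. By Lemma \ref{le:mono}, it suffices to show that
\begin{equation}\label{eq:s}
s\ge cz^2/\delta^2.
\end{equation}
Since $z\le\delta$, we may assume that $s$ is small.

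On $\{\phi<0.45\}$ we have $|u|+|\nabla u|+\|\nabla^2u\|_{L^2}\le Cz$. Let
$$Z=\phi_{\bar p}\,\p_p,\qquad\theta=\bar Zu-u.$$
For $\xi$ supported in $\{\phi\le0.4\}$, the hermitian form associated with $\cD_t$ satisfies $\cD_t(u,\xi)=3\int(\theta+\beta u)\bar\xi w^2$, by integration by parts. This form is non-negative, so Cauchy-Schwarz gives
\begin{equation}\label{eq:theta}
\Big|\int\theta\,\xi\Big|\le Csz\,\|\xi\|_{W^{1,2}}
\end{equation}
for all such $\xi$. Differentiating $\theta$, we find
$$\phi_pu_{\bar p\bar q}=\theta_{\bar q},\qquad\phi_pu_{q\bar p}=u_q+\theta_q-\phi_{pq}u_{\bar p}.$$

We derive three integral identities, using $\Delta u=0$ and $|\Ric|\le\delta^2$. First take $\chi=(0.4-\phi)_+^4$. By (\ref{eq:theta}),
\begin{equation}\label{eq:i1}
\int\chi|u_{pq}|^2=-\int\chi'\theta_{\bar q}u_q+O(\delta^2z^2)=\int\chi''\theta\,Zu+O(\delta^2z^2)\le Csz^2.
\end{equation}
Next take $\chi=(0.3-\phi)_+^4$. Then
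\begin{equation}\label{eq:i2}
\begin{split}
\int\chi|u_{p\bar q}|^2&=-\int\chi'\phi_pu_{q\bar p}u_{\bar q}\\
&=-\int\chi'|\p u|^2+\int\chi''\theta\,\bar Zu+O(\delta z^2)\ge cz^2.
\end{split}
\end{equation}
Here the first term is at least $c\,\cI(0.3)\ge cz^2$, by $\cD_{0.3}\ge0$ and (\ref{eq:compare}). The other terms are $O(sz^2)$.

Finally take $\chi=(0.35-\rho)_+^4$. Since $u_{p\bar q}=\rho_{p\bar q}-g_{p\bar q}$, we have $e(\rho)_q=\rho_pu_{q\bar p}+\rho_{\bar p}\rho_{pq}$. So by (\ref{eq:rho1}),
\begin{equation}\label{eq:i3}
\begin{split}
\int\chi\big(|u_{p\bar q}|^2+\rho_{pq}u_{\bar p\bar q}\big)&=-\int\chi'e(\rho)_qu_{\bar q}+O(\delta^2z)\\
&=\int\chi''e(\rho)\rho_qu_{\bar q}+O(\delta^2z)=O(\delta^2z).
\end{split}
\end{equation}
Insert (\ref{eq:i1}), (\ref{eq:i2}) and $\|\rho_{pq}\|_{L^2}\le C\delta$ into (\ref{eq:i3}). This gives $cz^2\le C\delta s^{1/2}z+C\delta^2z$, which implies (\ref{eq:s}) when $K$ is large.
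\end{proof}

Now fix $\eta=c_1/2$. If $\eps$ is small, then
\begin{equation}\label{eq:zdelta}
z_j\le\delta_j\quad\text{throughout every $\eps$-neck.}
\end{equation}
This holds for $j\le a+3$ by definition. Suppose that it holds up to $j$. The right side of (\ref{eq:z}) is increasing in $z_j\in[0,\delta_j]$, so
$$z_{j+1}\le(1-c_1+C\delta_j)\delta_j\le\delta_j/(1+\eta)\le\delta_{j+1}.$$
Hence the potentials $\phi_j$ and the two lemmas above are available for all $j\ge a+3$ in the neck.

\subsection{Localization of the volume}

The goal of this subsection and the next is the following weak \L ojasiewicz inequality.

\begin{prop}\label{prop:loj}
There are $\eps_0>0$ and $C$, depending on $n$ and $\kappa$, such that any two indices $j,k$ in an $\eps$-neck with $\eps\le\eps_0$ satisfy
$$|v_j-v_k|\le C\Big(\delta_j+\delta_k+\frac1{S(j)}+\frac1{S(k)}\Big).$$
\end{prop}

The proof is by compactness. A {\it neck sequence} is a sequence of $\kappa$-admissible manifolds $X_i$, viewed at scales $j_i$ lying in $\eps_i$-necks, with $\eps_i\to0$ and $S(j_i)\to\infty$. We pass to subsequences freely and drop the index $i$. Constants may depend on the sequence, but not on $i$.

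Renumber the scales so that $j_i=0$. Put $S=\lfloor S(j_i)/4\rfloor$, and let $\cC$ be the limit cone. For any choice of scales $|k_i|\le3S$, we again have a neck sequence, and Lemma \ref{le:DS}(b) applies to it. Let $Z_k=(\phi_k)_{\bar p}\p_p$; this vector field is unchanged by rescaling.

Apply Lemma \ref{le:DS}(a) and the gradient estimate at scale $-3S$. This gives a fixed $m$ and sections $\sigma$ of $K_X^m$ such that, after normalization at scale $0$,
\begin{equation}\label{eq:sigma}
c\le|\sigma|\le C,\qquad|\nabla\sigma|\le C2^{-S}\qquad\text{on }B_{-2S}.
\end{equation}

In this subsection, $f=(f_1,\dots,f_N)$ are holomorphic functions on balls with radii tending to infinity. We assume that they converge to non-zero homogeneous generators of $\cR$, of degrees $d^0=(d_1^0,\dots,d_N^0)\in\mathbb{R}_{>0}^N$. We also assume that we are given real vectors $d\to d^0$ and numbers $\tau\to0$, with $\tau\ge\delta_0$, such that
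\begin{equation}\label{eq:eigen}
\|Z_kf_l-d_lf_l\|_{L^2(B_k)}=O(\tau)\quad\text{for each fixed }k.
\end{equation}
The letter $I$ denotes a subset of $\{1,\dots,N\}$ with $n$ elements. The next lemma is an approximate Duistermaat-Heckman formula.

\begin{lemma}\label{le:DH}
There are integers $m_I\ge0$, independent of $i$, $d$ and $\tau$, such that
$$P(d):=\sum_I\frac{m_I}{\prod_{l\in I}d_l}=c_n'v_0^{n-1}+O(\tau),$$
where $c_n'>0$ is a dimensional constant. If $m_I>0$, then the limits of $f_I=(f_l)_{l\in I}$ are algebraically independent.
\end{lemma}

\begin{proof}
Any $n+1$ of the generators satisfy a polynomial relation on $\cC$. Take $t_l=e^{-Ab_l}$, with $b_l>0$ rationally independent and $A$ large. Then no point of $\cC$ has $n+1$ of the numbers $|f_l|^2/t_l$ in $[\frac14,4]$, because one monomial of the relation would dominate all the others.

Fix a large ball $B=B_k$, and write $\phi=\phi_k$ and $Z=Z_k$. For large $i$, no point of $B$ has $n+1$ of these numbers in $[\frac12,3]$, and $|f|$ is large near $\p B$. Consider the subset of $B$ on which
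$$\tfrac12<|f_l|^2/t_l<3\quad(l\in I),\qquad|f_l|^2/t_l<3\quad(l\notin I).$$
On it we actually have $|f_l|^2/t_l<\frac12$ for $l\notin I$. So $f_I$ maps it properly to a product of annuli. Let $m_I$ be the degree of this map. The degree is bounded because $|\nabla f|\le C$, so we may assume that it is independent of $i$. If $m_I>0$, then $f_I(\cC)$ contains an open set, which proves the last claim.

Choose a smooth non-decreasing function $H$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define $\psi_l$ by $t\psi_l'(t)=H(t/t_l)$, and put $H_l=H(|f_l|^2/t_l)$. Then $\ddb\psi_l(|f_l|^2)=dH_l\wedge d\arg f_l$. For $0\le s\le1$, let
$$\Psi=\sum_l\frac{\psi_l(|f_l|^2)}{d_l}-\phi,\qquad\omega_s=\omega+s\ddb\Psi,\qquad h_s=(1-s)\phi+s\sum_lH_l.$$
We have $0\le\omega_s\le C\omega$. For every continuous $F$ which vanishes when $\sum H_l\ge1$,
\begin{equation}\label{eq:end}
\int F(H_1,\dots,H_N)\frac{\omega_1^n}{n!}=(2\pi)^n\sum_I\frac{m_I}{\prod_{l\in I}d_l}\int_{\mathbb{R}_{>0}^I}F,
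\end{equation}
where the variables outside $I$ are set to zero.

Put $\cE=|e(\phi)|+\sum|Zf_l-d_lf_l|$, so that $\|\cE\|_{L^2}=O(\tau)$. Directly from the definitions,
$$\iota_Z\omega_s=\sqrt{-1}\,\bar\p h_s+O(\cE),\qquad Z\Psi=\p_sh_s+O(\cE).$$
Contracting $\p\Psi\wedge\omega_s^n=0$ with $Z$ gives
\begin{equation}\label{eq:contract}
(\p_sh_s)\,\omega_s^n-n\sqrt{-1}\,\p\Psi\wedge\bar\p h_s\wedge\omega_s^{n-1}=O(\cE)\,\omega^n.
\end{equation}
Let $\chi$ be smooth, positive on $(-\infty,1)$ and zero on $[1,\infty)$. Then $\chi(h_s)$ has compact support in $B$. By Stokes' theorem and (\ref{eq:contract}),
$$\frac{d}{ds}\int\chi(h_s)\,\omega_s^n=O(\tau).$$
Evaluate the integral at $s=0$ by (\ref{eq:rho2}) and (\ref{eq:phi}), and at $s=1$ by (\ref{eq:end}). This proves the lemma.
\end{proof}

Since $v_0\ge c$, we can fix $I$ with $m_I>0$. Let $df_I=\bigwedge_{l\in I}df_l$, and define the holomorphic function
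$$J=(df_I)^{\otimes m}/\sigma.$$
By (\ref{eq:sigma}), the limit of $\sigma$ is parallel. So $J$ converges to a non-zero homogeneous element of $\cR$, of degree $m(\sum_Id_l^0-n)$. The next lemma says that a Futaki invariant almost vanishes.

\begin{lemma}\label{le:futaki}
Let $a\in\mathbb{R}^N$ be fixed. Let $Q_0,\dots,Q_{N-n}$ be polynomials in $N$ variables, of bounded degree, whose coefficients converge as $i\to\infty$. Assume that:
\begin{itemize}
\item each $Q_\nu$ is homogeneous for the weights $a$, and $Q_0$ has weight $m(\sum_Ia_l-n)$;
\item the limit of $\det(\p_lQ_\nu)_{l\notin I,\,\nu\ge1}$ is not identically zero on $\cC$;
\item there are numbers $L\to\infty$ such that, on each fixed ball,
$$|J-Q_0(f)|+\sum_{\nu\ge1}|Q_\nu(f)|+|\nabla\sigma|=O(e^{-L}).$$
\end{itemize}
Then $P'(d)\cdot(a-d)=O(\tau+1/L)$.
\end{lemma}

\begin{proof}
We keep the notation of the previous proof, with $B$ sufficiently large.

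\vspace{0.05in}\noindent{\it Step 1: a vector field.} Let $\Gamma=(Q_0\det(\p_lQ_\nu))(f)$ and $\ell=\log|\Gamma|$. On the set $\{\ell>-L/10\}$ we have $|J|\ge c|\Gamma|$. Define a holomorphic vector field $W$ on this set by
$$Wf_l=a_lf_l\qquad(l\in I).$$
It satisfies $|W|\le C/|\Gamma|$.

The functions $Q_\nu(f)$ for $\nu\ge1$ and $J-Q_0(f)$ have gradients $O(e^{-L})$. Apply $W$ to them, use Euler's identity, and invert the matrix $(\p_lQ_\nu)$. This gives
$$Wf_l=a_lf_l+O(e^{-L/2})\ \text{ for all }l,\qquad\frac{WJ}{J}=m\Big(\sum_Ia_l-n\Big)+O(e^{-L/2}),$$
and also $W\ell=O(1)$. The form $\omega^n$ is a constant multiple of $df_I\wedge\overline{df_I}/|J\sigma|^{2/m}$. Therefore
\begin{equation}\label{eq:div}
{\rm div}\,W=\sum_Ia_l-\frac1mW\log|J\sigma|^2=n+O(e^{-L/2}).
\end{equation}

\vspace{0.05in}\noindent{\it Step 2: a cutoff.} The function $\ell$ is subharmonic and bounded above, and $\Gamma$ has a non-zero limit. So $\ell$ is bounded in $L^1$ on fixed balls, by the weak Harnack inequality. In particular,
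\begin{equation}\label{eq:bad}
\Vol\big(B\cap\{\ell<-L/40\}\big)\le C/L.
\end{equation}
Let $\gamma=\gamma_0(\ell/L)$, where $\gamma_0$ is a fixed smooth cutoff equal to $0$ below $-\frac1{20}$ and to $1$ above $-\frac1{30}$. Choose a smooth convex function $F$, constant near $-\infty$, with $F''\ge1$ on $[-\frac L{20},-\frac L{30}]$ and $|F(t)|\le CL|t|$. Integrating $\Delta F(\ell)=F''(\ell)|\p\ell|^2$ against a cutoff with bounded Laplacian gives
$$\int_B|\nabla\gamma|^2\le C/L.$$

Since $W$ is holomorphic, $\bar WW\phi=|W|^2$. Integrate by parts, using $|W\phi|\le C|W|$ and (\ref{eq:div}). We get
$$\int\xi^2|W|^2\le C\int(|W\xi|^2+\xi^2)$$
for real $\xi$ compactly supported in $B\cap\{\ell>-L/10\}$. If $\xi=\xi_1(f)\xi_2(\ell/L)$ with fixed cutoffs $\xi_1,\xi_2$, then $W\xi=O(1)$ by Step 1. Take $\xi_2$ supported first in $(-\frac1{10},\infty)$, and then in $(-\frac1{10},-\frac1{40})$. On the union of the supports of the functions $\chi(h_s)$, we obtain from (\ref{eq:bad})
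\begin{equation}\label{eq:W}
\int\gamma|W|^2\le C,\qquad\int_{{\rm supp}\,\nabla\gamma}|W|^2\le\frac CL,\qquad\int(1+|W|)|\nabla\gamma|\le\frac CL.
\end{equation}

\vspace{0.05in}\noindent{\it Step 3: localization.} Let $k_s=(1-s)W\phi+s\sum_la_lH_l/d_l$. Then $|k_s|\le C(1+|W|)$, and
$$\iota_W\omega_s=\sqrt{-1}\,\bar\p k_s+O(e^{-L/2}),\qquad W\Psi=\p_sk_s+O(e^{-L/2}).$$
So $k_s$ satisfies (\ref{eq:contract}) with $e^{-L/2}$ in place of $\cE$. By Stokes' theorem and (\ref{eq:W}),
$$\frac d{ds}\int\gamma\,k_s\,\chi(h_s)\frac{\omega_s^n}{n!}=O(\tau+1/L).$$

Put $\chi_1(t)=\int_t^\infty\chi$, and
$$A_0=(2\pi)^n\int_{\mathbb{R}^n_{>0}}\chi_1\Big(\sum H_l\Big)=(2\pi)^n\int_{\mathbb{R}^n_{>0}}H_1\,\chi\Big(\sum H_l\Big).$$
At $s=1$ the integral is $-A_0P'(d)\cdot a+O(1/L)$, by (\ref{eq:end}) and (\ref{eq:bad}). At $s=0$ it is
$$-\int\gamma\,W\chi_1(\phi)=\int\chi_1(\phi)(\gamma\,{\rm div}\,W+W\gamma)=nA_0P(d)+O(\tau+1/L),$$
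by (\ref{eq:div}) and the proof of Lemma \ref{le:DH}. Since $nP(d)=-P'(d)\cdot d$, the lemma follows.
\end{proof}

We now apply this to the cone itself. In each degree $D$, choose monomials in the generators which form a basis of $\cR_D$, and call them {\it basic}. The ideal of $\cC$ is generated by finitely many relations, each of which expresses one monomial through the basic ones of the same degree. Let $Q_0$ be the expression of $\lim J$ through basic monomials.

Let $\cA\subset\mathbb{R}^N$ be the set of weights $a$ for which all these relations are homogeneous, and $Q_0$ is homogeneous of weight $m(\sum_Ia_l-n)$. This is an affine subspace through $d^0$, defined by finitely many linear equations with integer coefficients.

The following lemma is the volume minimization principle of \cite{MSY}, used as in \cite{DS2}. We include its short proof in the present setting.

\begin{lemma}\label{le:MSY}
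The point $d^0$ is the unique minimum of $P$ on $\cA\cap\mathbb{R}_{>0}^N$. Consequently the spectra of the limits of all neck sequences lie in one countable set.
\end{lemma}

\begin{proof}
Condition (\ref{eq:eigen}) holds with $d=d^0$ and some $\tau\to0$, simply by convergence. By the Jacobian criterion, some $N-n$ of the generating relations satisfy the determinant condition of Lemma \ref{le:futaki}. For $a\in\cA$, apply that lemma to these fixed polynomials and $Q_0$, with $L\to\infty$ slowly. We get $P'(d^0)\cdot(a-d^0)=0$. Since $P$ is convex, $d^0$ is a minimum.

The term of $P$ indexed by $I$ is strictly convex in its variables. So any other minimum $a$ agrees with $d^0$ on $I$. The diagonal vector field with weights $a-d^0$ is then tangent to $\cC$ and kills $f_I$. Hence it vanishes on $\cC$, and $a=d^0$.

For any neck sequence, generators of $\cR$ can be lifted by Lemma \ref{le:DS}(b). There are only countably many pairs $(P,\cA)$, which proves the last claim.
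\end{proof}

\subsection{The proof of Proposition \ref{prop:loj}}

Fix a neck sequence, and set $\tau=\delta_0+1/S$. We will show that along a subsequence,
\begin{equation}\label{eq:claim}
v_0=v_\infty+O(\tau)\quad\text{with $v_\infty$ independent of $i$.}
\end{equation}
This implies the proposition. Indeed, a sequence of counterexamples with $\eps_i\to0$ and $C_i\to\infty$ gives two neck sequences, at the scales $j_i$ and $k_i$. They have the same $v_\infty$, because $|v_{j_i}-v_{k_i}|\le\eps_i^2$. Then (\ref{eq:claim}) gives a contradiction.

Write $\|F\|_k$ for the $L^2$ norm on $B_k$ with respect to the normalized volume.

\vspace{0.1in}\noindent{\it Step 1: all limit cones at scales $|k|\le3S$ have the same spectrum, with multiplicities.}

Let $2^{-\lambda_\nu(k)}$ be the $\nu$-th singular value of the restriction map from $L^2$ holomorphic functions on $B_k$ to those on $B_{k+1}$. Along any convergent sequence of scales, $\lambda_\nu(k)$ tends to the $\nu$-th degree of the limit cone. This follows from the min-max principle: compactness of holomorphic functions gives one inequality, and Lemma \ref{le:DS}(b) gives the other. Hence $\max_k|\lambda_\nu(k+1)-\lambda_\nu(k)|\to0$. If $\lambda_\nu(0)$ and some $\lambda_\nu(k_i)$ had different limits, every number between them would be a degree of a limit cone. This contradicts Lemma \ref{le:MSY}.

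As in \cite{DS2}, a three circle property follows. If $D'$ is not in the spectrum and $i$ is large, then every holomorphic $F$ on $B_{k-1}$, with $|k|\le2S+1$, satisfies
\begin{equation}\label{eq:three}
\|F\|_k\ge2^{-D'}\|F\|_{k-1}\quad\Longrightarrow\quad\|F\|_{k+1}\ge2^{-D'}\|F\|_k.
\end{equation}
Indeed, on a cone $\|F\|_k^2\le\|F\|_{k-1}\|F\|_{k+1}$, with equality only for homogeneous $F$. So a limit of counterexamples would be homogeneous of degree $D'$.

\vspace{0.1in}\noindent{\it Step 2: functions of a given degree along the neck.}

Let $D$ be in the spectrum. We construct a space $E_D$ of holomorphic functions on $B_{-2S}$ which converges to $\cR_D$ and satisfies
\begin{equation}\label{eq:growth}
\|F\|_k=2^{-kD+o(1)|k|}\|F\|_0\qquad(F\in E_D,\ |k|\le2S).
\end{equation}

At scale $-2S$, lift a basis of the functions of degree at most $D$ on the limit cone. By (\ref{eq:three}), the elements of their span satisfy $\|F\|_{k+1}\ge2^{-D-o(1)}\|F\|_k$ for all $|k|\le2S$.

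At scale $2S$, lift a basis of the functions of degree less than $D$. Let $E_D$ consist of the elements of the first span which are orthogonal in $L^2(B_{2S})$ to these lifts. They satisfy $\|F\|_{k+1}\le2^{-D+o(1)}\|F\|_k$ at $k=2S$, and so at all earlier scales by (\ref{eq:three}). This proves (\ref{eq:growth}).

By Step 1, $\dim E_D\ge\dim\cR_D$. By (\ref{eq:growth}), an orthonormal basis of $E_D$ for $\|\cdot\|_0$ converges to orthonormal elements of $\cR_D$. So the dimensions agree.

\vspace{0.1in}\noindent{\it Step 3: approximation by $E_D$.}

Let $\tau'\ge0$. Suppose that $F_k$ are holomorphic functions on $B_k$, for $|k|\le S$, with
$$\|F_k\|_k\le C2^{-kD+o(1)|k|},\qquad\|F_k-F_{k+1}\|_{k+1}\le C\tau'(1+|k|)2^{-kD+o(1)|k|}.$$
We claim that there is $F\in E_D$ such that
\begin{equation}\label{eq:shadow}
\|F_k-F\|_k=O(\tau'+e^{-cS})\quad\text{for each fixed }k.
\end{equation}

Let $F$ be the projection of $F_0$ to $E_D$ in $L^2(B_0)$, and subtract it from every $F_k$. Choose $\varsigma>0$ smaller than the distance from $D$ to the rest of the spectrum. Let
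$$M=\max_{|k|\le S}\,2^{kD-\varsigma|k|}\|F_k\|_k,$$
and let the maximum be attained at $k^*$. Suppose that $M/(\tau'+2^{-\varsigma S/4})\to\infty$. Then $|k^*|\le S/2$.

At scale $k^*$, the functions $F_{k^*+l}/\|F_{k^*}\|_{k^*}$ converge to restrictions of a single holomorphic function $F_\infty$ on a limit cone. It satisfies
$$\|F_\infty\|_0=1,\qquad\|F_\infty\|_l\le2^{-lD+\varsigma\lim(|k^*+l|-|k^*|)}\quad(l\in\mathbb{Z}).$$
So $F_\infty$ is homogeneous of degree $D$. Taking $l=\pm1$ then forces $k^*=0$ for large $i$. But in that case $F_\infty$ is orthogonal to $\cR_D$, a contradiction. This proves (\ref{eq:shadow}).

\vspace{0.1in}\noindent{\it Step 4: almost homogeneous generators.}

Let $F\in E_D$ with $\|F\|_0=1$. We have $(Z_kF)_{\bar q}=(\phi_k)_{\bar p\bar q}F_p$. By (\ref{eq:phi}) and H\"ormander's estimate, there is a holomorphic $F_k$ with $\|F_k-Z_kF\|_k\le C\delta_k\|F\|_{k-3}$. Also $|Z_k-Z_{k+1}|\le C\delta_k$ on $B_{k+1}$ at scale $k$, and $\delta_k\le(1+|k|)\tau$. So Step 3 gives $F'\in E_D$ with
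$$\|Z_kF-F'\|_k=O(\tau)\quad\text{for each fixed }k.$$

Give $E_D$ the $L^2$ inner product with weight $w^2$, where $w=(\frac12-\phi_0)_+$. The compression of $Z_0$ to $E_D$ is self-adjoint, because for holomorphic $F,\tilde F$,
$$\int(Z_0F)\overline{\tilde F}\,w^2=\frac13\int F_p\overline{\tilde F_p}\,w^3.$$
Take orthonormal eigenbases, for finitely many $D>0$ such that the spaces $\cR_D$ generate $\cR$. We obtain functions $f_l$ and real eigenvalues $d_l\to d_l^0$ which satisfy (\ref{eq:eigen}). Let $P$, $I$, $J$ and $\cA$ be associated with these functions as in Subsection 3.3.

\vspace{0.1in}\noindent{\it Step 5: the upper bound.}

Apply Step 3, with $\tau'=0$, to a fixed monomial in $f$ of $d^0$-weight $D$. It shows that the monomial lies within $O(e^{-cS})$ of $E_D$ on each fixed ball. The same holds for $J$ in its own degree, by (\ref{eq:sigma}) and the gradient estimate.

The basic monomials converge to a basis of $\cR_D$. Hence each generating relation of $\cC$, and the expression for $\lim J$, lifts to an identity
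\begin{equation}\label{eq:lift}
M(f)=\sum_{M'}c_{M,M'}M'(f)+O(e^{-cS}),\qquad J=\sum_{M'}c_{M'}M'(f)+O(e^{-cS}).
\end{equation}
Here $M'$ runs over the basic monomials of the relevant degree, and the coefficients converge to those on $\cC$.

These polynomials are homogeneous for the weights $d^0$. So Lemma \ref{le:futaki} applies with $a=d^0$ and $L=cS$. By convexity,
$$P(d^0)\ge P(d)+P'(d)\cdot(d^0-d)=P(d)-O(\tau).$$

\vspace{0.05in}\noindent{\it Step 6: the lower bound.}

Write $Z=Z_0$, and let $d(M)$ be the weight of a monomial $M$ for the weights $d$. Apply $Z-d(M)$ to the first identity in (\ref{eq:lift}). This gives
$$\sum_{M'}c_{M,M'}\big(d(M')-d(M)\big)M'(f)=O(\tau)\quad\text{in }L^2(B_0).$$
Hence $d(M')-d(M)=O(\tau)$ whenever $\lim c_{M,M'}\ne0$.

Next, $Zf_l-d_lf_l$ and its $\bar\p$ are $O(\tau)$ in $L^2(B_0)$. So its full gradient is $O(\tau)$ in $L^2(B_1)$. Thus
$$\nabla_Z\p f_l=\p(Zf_l)-\p f_l=(d_l-1)\p f_l+O(\tau)\quad\text{in }L^2(B_1).$$
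With (\ref{eq:sigma}), this gives $ZJ=m(\sum_Id_l-n)J+O(\tau)$. The second identity in (\ref{eq:lift}) now shows that $d(M')=m(\sum_Id_l-n)+O(\tau)$ whenever $\lim c_{M'}\ne0$.

So $d$ satisfies all the equations of $\cA$ up to $O(\tau)$, and ${\rm dist}(d,\cA)=O(\tau)$. Lemma \ref{le:MSY} gives $P(d)\ge P(d^0)-O(\tau)$.

By Steps 5 and 6 and Lemma \ref{le:DH}, we have $c_n'v_0^{n-1}=P(d^0)+O(\tau)$. This proves (\ref{eq:claim}), and hence Proposition \ref{prop:loj}.

\subsection{The proof of Theorem \ref{th:schauder}}

Fix $\eps=\eps(n,\kappa)$ small enough for all the preceding results.

\begin{lemma}\label{le:sum}
Every $\eps$-neck satisfies $\sum_{j=a}^bz_j\le C(n,\kappa)$.
\end{lemma}

\begin{proof}
For an integer $S\ge1$, let $E(S)=\sum_{S(j)\ge S}\delta_j^2$. If $E(3S)\ne0$, choose $j$ in the left half and $k$ in the right half of the neck, with
$$S\le S(j),S(k)<2S,\qquad\delta_j^2,\delta_k^2\le E(S)/S.$$
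The indices counted in $E(3S)$ have distance at least $S$ from the complement of $[j,k)$. So by (\ref{eq:drop}) and Proposition \ref{prop:loj},
$$E(3S)\le C\sum_{j\le l<k}\mu_l+\frac CS\le C\sqrt{\frac{E(S)}{S}}+\frac CS.$$
Thus $3S\,E(3S)\le C\sqrt{SE(S)}+C$. Since $E(1)\le C$, we conclude that $E(S)\le C/S$ for all $S$.

Now consider a non-empty block $\{j:2S\le S(j)<4S\}$. Choose $j_0$ in the left half with $S\le S(j_0)<2S$ and $\delta_{j_0}\le C/S$. Sum (\ref{eq:z}) over $j_0\le j\le b-S$, and use (\ref{eq:zdelta}). On the block this gives $\sum z_j^5/\delta_j^4\le C/S$. By Cauchy-Schwarz we also have $\sum\delta_j\le C$ on the block. H\"older's inequality gives
$$\sum z_j\le\Big(\sum z_j^5/\delta_j^4\Big)^{1/5}\Big(\sum\delta_j\Big)^{4/5}\le CS^{-1/5}.$$
Summing over $S=1,2,4,\dots$ proves the lemma.
\end{proof}

Let $u$ be as in Theorem \ref{th:schauder}, with $\sup|u|+\|\Delta u\|_{C^\alpha}\le1$. We claim that
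\begin{equation}\label{eq:campanato}
\Lambda_j:=4^j\inf_{h\text{ pluriharmonic}}\ \sup_{B_j}|u-h|\le C\quad\text{for all }j\ge0.
\end{equation}
Clearly $\Lambda_0\le C$ and $\Lambda_{j+1}\le4\Lambda_j$. By Lemma \ref{le:cover}, it suffices to show that $\Lambda_{b+1}\le C(\Lambda_a+1)$ for each $\eps$-neck $[a,b]$.

For $a+3\le j\le b$, put
$$u_j=u-\frac{\Delta u(x)}{n}\rho_j+\int_{B_{j-3}}G_y\big(\Delta u(y)-\Delta u(x)\big)\,dy.$$
This function is harmonic on $B_{j-3}$. At scale $j$ we have, on $B(2)$,
$$|u_j-u|\le C,\qquad|u_{j+1}-u_j|\le C(\delta_j^2+2^{-\alpha j}).$$
So Lemma \ref{le:mono} gives
$$N_{j+1}(u_{j+1})\le(1+C\beta_j)N_j(u_j)+C(\delta_j^2+2^{-\alpha j}).$$
By Lemma \ref{le:sum}, $\sum\beta_j\le C$. With the mean value inequality, we conclude that
$$\Lambda_{b+1}\le C(N_b(u_b)+1)\le C(N_{a+3}(u_{a+3})+1)\le C(\Lambda_a+1).$$
This proves (\ref{eq:campanato}).

Finally let $j\to\infty$ on the fixed smooth manifold $X$. Integrate $\ddb(u-h)$ against a rescaled cutoff in holomorphic coordinates which are unitary at $x$. Then (\ref{eq:campanato}) gives $|\ddb u|(x)\le C$. This completes the proof of Theorem \ref{th:schauder}.

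\section{Applications to the K\"ahler-Ricci Flow}

We first show that weak smallness of the Ricci form implies pointwise smallness.

\begin{prop}\label{prop:small}
Let $(X_i,\omega_i,x_i)$ be $\kappa$-admissible. Suppose that on $B(x_i,1)$ we have $|\nabla R|\le C$ and $\Ric=\vartheta_i+\ddb\psi_i$, where
$$e_i:=\|\vartheta_i\|_{L^1}+\sup|\psi_i|\to0.$$
Then $|\Ric|(x_i)\to0$.
\end{prop}

\begin{proof}
Take the trace and integrate against cutoffs on small balls. Since $|\nabla R|\le C$, we get $R(x_i)\to0$.

By Lemmas \ref{le:DS}(a) and \ref{le:cover} and an argument by contradiction, there is $r_0(n,\kappa)>0$ such that $B(x_i,r_0)$ carries a holomorphic section $\sigma$ of some $K_{X_i}^m$ with $\frac12\le|\sigma|\le2$. The function $u=\frac1m\log|\sigma|^2$ is uniformly bounded, and $\ddb u=\Ric$. So (\ref{eq:campanato}) holds for $u$ at all scales below $r_0$.

By Lemma \ref{le:cover}, we can choose scales $j_i\to\infty$ forming a neck sequence, so slowly that $4^{nj_i}e_i\to0$. At these scales, subtract from $u$ the pluriharmonic functions given by (\ref{eq:campanato}). The differences subconverge to a locally Lipschitz function $u_\infty$ on the unit ball of a cone. By the choice of $j_i$, $u_\infty$ is pluriharmonic on the regular part.

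Let $Z$ be the holomorphic vector field on the cone with $Z+\bar Z=r\p_r$. Then
$$F(y)=\int_0^1(Zu_\infty)(ty)\,\frac{dt}{t}$$
is holomorphic, and $u_\infty-2\,{\rm Re}\,F$ is constant. Truncate the homogeneous expansion of $F$, and lift it by Lemma \ref{le:DS}(b). This shows that $\Lambda_{j_i+3}\to0$. Theorem \ref{th:schauder} at scale $j_i+3$ now gives
$$|\Ric|(x_i)\le C\big(\Lambda_{j_i+3}+|R(x_i)|+2^{-j_i}\big)\to0.\qedhere$$
\end{proof}

\subsection{The proofs of Theorems \ref{th:main} and \ref{th:fano}}

We begin by checking that the flow is locally polarized. The form $(\omega(t)-\Phi^*\omega_Y)/(T-t)$ represents $2\pi c_1(X)$, so it is the curvature of a metric on $K_X^{-1}$. Cover $Y$ by finitely many Stein open sets on which $\omega_Y$ has a potential. Their preimages $U$ are weakly pseudoconvex, and so admit complete K\"ahler metrics. On each $U$, the bundle $K_X^{-1}$ has a metric with curvature $\omega(t)/(T-t)$. By (\ref{eq:JS1}), every $\omega(t)$-ball of a fixed small radius lies in one of these sets.

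Perelman's non-collapsing theorem (see \cite{ST}) and (\ref{eq:JS1}) give $\kappa>0$ such that $\Vol\,B_t(x,r)\ge\kappa r^{2n}$ for all $r\le\sqrt{T-t}$.

Suppose that Theorem \ref{th:main} fails. Choose $(x_i,t_i)$ at which $(T-t)|\Ric|$ attains its maximum over $X\times[0,t_i]$, with maximum value $\lambda_i\to\infty$. Rescale the flow parabolically by $\lambda_i/(T-t_i)$, and move $t_i$ to $0$. On $X\times[-2,0]$ we then have
$$|\Ric|\le1,\qquad|R|\le C/\lambda_i,\qquad|\Ric|(x_i,0)=1.$$
The time zero slice is $\kappa$-admissible at $x_i$, with $\lambda=\lambda_i$.

Along a Ricci flow, a solution of the heat equation bounded by $1$ has gradient at most $Cs^{-1/2}$ after time $s$, by Bochner's formula and the maximum principle. Apply Duhamel's formula to
\begin{equation}\label{eq:R}
(\p_t-\Delta)R=|\Ric|^2
\end{equation}
over time intervals of length $1/\lambda_i$. This gives $|\nabla R|\le C\lambda_i^{-1/2}$ for $t\in[-1,0]$.

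The metrics at these times are uniformly equivalent. Integrating (\ref{eq:R}) against a time independent Lipschitz cutoff gives
$$\int_{-1}^0\int_{B}|\Ric|^2\,dt\to0,$$
where $B$ is the unit ball about $x_i$ at time $0$. Choose $s_i\in[-1,0]$ at which the inner integral tends to zero. Since $\p_t\Ric=\ddb R$,
$$\Ric(0)=\Ric(s_i)+\ddb\int_{s_i}^0R\,dt.$$
Proposition \ref{prop:small} gives $|\Ric|(x_i,0)\to0$, a contradiction. This proves Theorem \ref{th:main}.

For Theorem \ref{th:fano} we have $T=1$, $Y$ is a point and $U=X$. In this case (\ref{eq:JS1}) is Perelman's estimate \cite{ST}. The normalized flow is $\omega(t)/(1-t)$ with time reparametrized, so its Ricci curvature is bounded.

\subsection{The proof of Theorem \ref{th:null}}

An irreducible subvariety $V$ has zero volume for $[\omega_T]$ exactly when $\dim\Phi(V)<\dim V$. So ${\rm Null}([\omega_T])$ is the union of the positive dimensional fibres of $\Phi$. In view of (\ref{eq:JS1}) and $\p_t\log\omega(t)^n=-R$, only the lower bound for $R$ needs proof.

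Suppose that there are $x_i\in{\rm Null}([\omega_T])$ and $t_i\to T$ with $(T-t_i)R(x_i,t_i)\le o(1)$. Let $A\ge1$ be the constant in Theorem \ref{th:main}. Rescale by $A/(T-t_i)$, and move $t_i$ to $0$. For $t\in[-1,0]$ we have $|\Ric|\le1$ and $R\ge-o(1)$. As before, $|\nabla R|\le C$, and each slice is $\kappa$-admissible at every point.

Let $K$ be the conjugate heat kernel based at $(x_i,0)$. By (\ref{eq:R}),
$$\int_{-1}^0\int_X|\Ric|^2K\,dt=R(x_i,0)-\int_XRK\,\Big|_{t=-1}\le o(1).$$
Because the Ricci curvature is bounded, Perelman's reduced distance bounds $K$ from below on each fixed ball about $x_i$, for $t\in[-1,-\frac12]$. So there are times $s_i$ in this interval at which $\Ric\to0$ in $L^2$ on every fixed ball. By Proposition \ref{prop:small}, the convergence is uniform on fixed balls.

By (\ref{eq:JS2}), the fibre through $x_i$ lies in a fixed ball at time $s_i$. Let $V$ be a component of this fibre, of dimension $k\ge1$. At time $s_i$,
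$$\int_V\Ric\wedge\omega^{k-1}=\frac1{A-s_i}\int_V\omega^k$$
for cohomological reasons. Hence $\sup_V|\Ric|\ge c$. This contradiction proves Theorem \ref{th:null}.

\section{Further Remarks}

Theorem \ref{th:fano} places the Fano flow within the theory of non-collapsed manifolds with bounded Ricci curvature. For example, the partial $C^0$ estimate of \cite{DS1} now applies directly to its time slices. Also, the Hamilton-Tian conjecture was proved in \cite{TZ} under the assumption of an $L^p$ Ricci bound with $p>n$. Theorem \ref{th:fano} verifies this assumption in every dimension. Its proof uses neither \cite{Ba} nor \cite{CW}, so it gives another route to that conjecture.

The examples in \cite{LTZ} show that the Ricci tensor cannot be replaced by the full curvature tensor in Theorems \ref{th:main} and \ref{th:fano}.

Two cases considered in \cite{Z} are not treated here. One is the twisted flow for an arbitrary nef class, for which Conjecture 5.2 of that paper is also stated. The other is the infinite time singularity, where the flow need not be locally polarized. The polarization enters Theorem \ref{th:schauder} only through Lemma \ref{le:DS}(a), and the conclusion makes sense without it. This suggests the following.

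\begin{conjecture}
The estimate of Theorem \ref{th:schauder} holds on every closed K\"ahler manifold with $|\Ric|\le1$ and $\Vol\,B(x,1)\ge\kappa$.
\end{conjecture}

\end{document}
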